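\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}[cor]{Lemma}

\title{The S-inequality on real and complex spheres,\\ via a Kruskal--Katona theorem for Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Pe\l czy\'nski's conjecture, the complex S-inequality: among circled convex sets of given Gaussian measure in $\C^n$, cylinders have the smallest dilations. We also prove Lata\l a's conjecture on the volume of convex hulls of symmetric subsets of the sphere, and the S-inequality for all rotation-invariant log-concave measures. These results follow from an S-inequality for the uniform measure on the sphere, which in the complex case holds for all balanced pseudoconvex domains. The main tool is a sharp continuous Kruskal--Katona theorem: among measurable families of $k$-dimensional subspaces of $\R^n$ or $\C^n$ of given measure, caps have the smallest shadow in every dimension $l>k$.
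\end{abstract}

\section{Introduction}

Let $\F\in\{\R,\C\}$, $d=\dim_\R\F$ and $n\ge2$. For $p>0$ put
\[
P_p=\{x\in\F^n:|x_1|\le p\}.
\]
This is a strip if $\F=\R$ and a cylinder if $\F=\C$. A measure $\nu$ satisfies the \emph{S-inequality} for a set $K$ if, for every $p>0$,
\begin{equation}\label{S}
\nu(K)\ge\nu(P_p)\quad\Longrightarrow\quad \nu(tK)\ge\nu(tP_p)\ \text{ for all }t\ge1. \tag{S}
\end{equation}

\subsection{Previous results}

Lata\l a and Oleszkiewicz \cite{LO} proved \eqref{S} for the Gaussian measure and all symmetric convex sets in $\R^n$. This settled a conjecture of Shepp, after partial results of Sudakov and Zalgaller \cite{SZ} and of Kwapie\'n and Sawa \cite{KS}. Nayar and Tkocz \cite{NT1,NT2} proved \eqref{S} for exponential, Weibull, Gamma and related product measures, for sets that are stable under decreasing the moduli of the coordinates. In \cite{NT2} they single out two open problems.

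\emph{The complex case.} Pe\l czy\'nski conjectured that \eqref{S} holds for the Gaussian measure on $\C^n$ and all convex sets that are circled, meaning that $e^{i\theta}K=K$ for all real $\theta$. Tkocz \cite{Tk} proved this as long as the measure of $tK$ stays below a constant $c>0.64$. He also recorded Lata\l a's example showing that the isoperimetric statement behind the method of \cite{LO} fails here for large sets. Nayar and Tkocz \cite{NT1} proved the inequality for complete Reinhardt sets.

\emph{Rotation-invariant measures.} In his ICM address, Lata\l a \cite[Conjecture~5.1]{La} asked whether \eqref{S} holds for symmetric convex sets and all radially nonincreasing densities on $\R^n$.\footnote{We follow the formulation in \cite{NT2}. The text of \cite{La} has ``nondecreasing'', in which case strips have infinite measure.} He also conjectured \cite[Conjecture~5.2]{La} that, among symmetric subsets of the sphere of given measure, spherical strips have convex hulls of least volume. For $n\le3$ he refers to \cite{SZ}. Non-sharp bounds on how the spherical measure of a convex set changes under dilation were obtained by De and Servedio \cite{DS}, using random planar sections.

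\subsection{New results}

A \emph{gauge} on $\R^n$ is a seminorm. A \emph{gauge} on $\C^n$ is a function $N:\C^n\to[0,\infty)$ such that $N(\lambda z)=|\lambda|N(z)$ for $\lambda\in\C$ and $\log N$ is plurisubharmonic; we allow $N\equiv0$. Complex seminorms are gauges. So are the Minkowski functionals of balanced pseudoconvex domains, and the functions $|Q|^{1/D}$ with $Q$ a homogeneous polynomial of degree $D\ge1$. The restriction of a gauge to an $\F$-linear subspace is a gauge.

A \emph{gauge body} is a set $K=\{N\le1\}$ with $N$ a gauge. Every closed convex set with nonempty interior that is symmetric (for $\R$) or circled (for $\C$) is a gauge body. Let $\sigma$ be the uniform probability measure on the unit sphere, regarded as a measure on $\F^n$.

\begin{thm}\label{A}
The measure $\sigma$ satisfies \eqref{S} for every gauge body in $\F^n$.
\end{thm}

\begin{thm}\label{B}
Let $\nu$ be a probability measure on $\F^n$ with density $f(|x|)$, where $s\mapsto f(e^s)$ is log-concave on $\R$. Then $\nu$ satisfies \eqref{S} for every gauge body.
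\end{thm}

Theorem \ref{B} covers all rotation-invariant log-concave densities. It also covers the densities proportional to $e^{-|x|^\alpha}$ for all $\alpha>0$, and the Cauchy-type densities. For the real Gaussian measure it gives a new proof of the theorem of \cite{LO}. Monotonicity of $f$ alone is not enough: in Section \ref{counter} we show that Conjecture~5.1 of \cite{La}, in its full generality, is false for every $n\ge2$.

\begin{cor}[Pe\l czy\'nski's conjecture]\label{pel}
Let $\gamma$ be the standard Gaussian measure on $\C^n$. If $K$ is a circled convex set or a balanced pseudoconvex domain, then
\[
1-\gamma(tK)\le\bigl(1-\gamma(K)\bigr)^{t^2}\qquad(t\ge1).
\]
Equality holds for cylinders.
\end{cor}

\begin{cor}[Lata\l a's Conjecture 5.2]\label{hull}
If $A\subset S^{n-1}\subset\R^n$ is measurable and symmetric, and $\sigma(A)=\sigma(P_p)$, then $\vol(\conv A)\ge\vol\bigl(\conv(P_p\cap S^{n-1})\bigr)$.
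\end{cor}

\begin{cor}[Sharp comparison of moments]\label{mom}
Let $0<q<p<\infty$, and let $X$ be a rotation-invariant random vector in $\F^n$ with $0<\E|X|^p<\infty$. For every gauge $N$,
\[
\frac{\|N(X)\|_p}{\|X_1\|_p}\le\frac{\|N(X)\|_q}{\|X_1\|_q}.
\]
In particular, for every homogeneous polynomial $Q$ of degree $D$ on $\C^n$, the ratio $\|Q\|_{L^p(\sigma)}/\|z_1^D\|_{L^p(\sigma)}$ is nonincreasing in $p\in(0,\infty)$.
\end{cor}

The real case of Corollary \ref{mom} already follows from \cite{LO}. The complex case shows that the best Kahane--Khinchin constant for complex Gaussian sums in complex normed spaces is the scalar one, $\Gamma(1+p/2)^{1/p}/\Gamma(1+q/2)^{1/q}$. The polynomial inequality was known when one of the two exponents is $2$ (and hence when it is an even integer), by Lieb and Solovej's solution of the Wehrl problem for symmetric $SU(n)$ coherent states \cite{LS}. For $n=2$ it was known for all exponents; see \cite{KNOT,Fr}.

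\subsection{The shadow theorem}

For $1\le k\le n-1$ let $\Gr_k$ be the Grassmannian of $k$-dimensional $\F$-subspaces of $\F^n$, with invariant probability measure $\sigma_k$. Let $\Pi_E$ be the orthogonal projection onto $E$. For a unit vector $v$ and $\varphi\in[0,\pi/2]$ define the \emph{cap} and its measure by
\[
C_k(v,\varphi)=\{E\in\Gr_k:|\Pi_Ev|>\cos\varphi\},\qquad V_k(\varphi)=\sigma_k(C_k(v,\varphi)).
\]
For $k<l$ and $L\in\Gr_l$, let $Rf(L)$ be the average of $f$ over the $k$-dimensional subspaces of $L$. The \emph{shadow} of a Borel set $A\subset\Gr_k$ is
\[
\partial_lA=\{L\in\Gr_l:R\one_A(L)>0\}.
\]
Every $L\in\partial_lA$ contains a member of $A$, so lower bounds for $\partial_lA$ also apply to the shadow in the usual combinatorial sense. Since $\max_{E\subset L}|\Pi_Ev|=|\Pi_Lv|$, we have $\partial_lC_k(v,\varphi)=C_l(v,\varphi)$.

\begin{thm}\label{C}
Let $1\le k<l\le n-1$, and let $A\subset\Gr_k$ be a Borel set with $\sigma_k(A)=V_k(\varphi)$. Then
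\[
\sigma_l(\partial_lA)\ge V_l(\varphi).
\]
If $0<\varphi<\pi/2$, equality holds only when $A$ is a cap, up to a null set.
\end{thm}

The case $(k,l)=(1,n-1)$ has the following consequence.

\begin{cor}\label{orth}
Let $n\ge3$, and let $A,A'\subset\Gr_1$ be Borel sets of measures $V_1(\varphi)$ and $V_1(\varphi')$. If no line of $A$ is orthogonal to a line of $A'$, then $\varphi+\varphi'\le\pi/2$. In particular, a Borel set of lines in $\C^n$ without orthogonal pairs has measure at most $2^{1-n}$.
\end{cor}

For $\F=\R$ and $A=A'$ this is Kalai's double-cap conjecture \cite{Ka}. The real orthogonality problem is the subject of a recent preprint of Ibiapina, Gomes, Pio, Belo and Ferreira \cite{IGPBF}, so we claim no novelty for $\F=\R$, $(k,l)=(1,n-1)$. We do not use that work and have not compared the proofs. The last assertion of Corollary \ref{orth} is the complex double-cap conjecture, which arose in Montina's work on the simulation of quantum channels \cite{Mo}. To our knowledge, Theorems \ref{A}--\ref{C} and their corollaries are new apart from the cases credited above.

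\paragraph{Method.}
Incidence of subspaces is preserved by $GL_n(\F)$, but the measures $\sigma_k$ are not. We take an extremal pair of families and move it by linear maps. A suitable sum of second variations depends only on the radii of the families and on their first variations. This forces the extremal families to be caps, unless the first variations vanish. A maximum principle excludes that possibility. Theorem \ref{A} then follows by averaging over real $3$-dimensional or complex $2$-dimensional subspaces, where it becomes a linear inequality.

The existence argument for an extremal pair follows an idea of DeCorte and Pikhurko \cite{DP}. Summing second variations over a finite-dimensional family of deformations goes back at least to Lawson and Simons \cite{LaS}; see also Klartag \cite{Kl} for projective deformations in convex geometry.

\section{Proof of the shadow theorem}

\subsection{The radius and moment matrix of a family}

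For uniform $E\in\Gr_k$, the variable $|\Pi_Ev|^2$ has the beta distribution with parameters $dk/2$ and $d(n-k)/2$. Hence, on $(0,\pi/2)$,
\[
V_k'(\varphi)=c_k\cos^{dk-1}\varphi\,\sin^{d(n-k)-1}\varphi
\]
for a constant $c_k>0$. Put
\[
h_k(\varphi)=\frac{V_k''(\varphi)}{V_k'(\varphi)}=(d(n-k)-1)\cot\varphi-(dk-1)\tan\varphi .
\]
For $1\le k<l\le n-1$ it follows that
\begin{equation}\label{h}
h_l\text{ is strictly decreasing},\qquad h_k(\varphi)-h_l(\varphi)=\frac{d(l-k)}{\sin\varphi\cos\varphi}.
\end{equation}

The \emph{radius} of a Borel set $A\subset\Gr_k$ is $r(A)=V_k^{-1}(\sigma_k(A))\in[0,\pi/2]$. If $0<\sigma_k(A)<1$, define
\[
M_A=\frac{d}{V_k'(r(A))}\int_A(n\Pi_E-kI)\dd\sigma_k(E).
\]
This is a self-adjoint matrix of trace zero.

\begin{lemma}\label{bath}
Let $\alpha=r(A)\in(0,\pi/2)$ and $|v|=1$. Then $\langle M_Av,v\rangle\le\sin\alpha\cos\alpha$. Equality holds only if $A=C_k(v,\alpha)$ up to a null set.
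\end{lemma}

\begin{proof}
The cap $C_k(v,\alpha)$ is a superlevel set of the function $n|\Pi_Ev|^2-k$, whose level sets are null. So among sets of the same measure it is, up to null sets, the unique maximizer of the integral of this function. For the cap,
\[
d\int_0^\alpha(n\cos^2\varphi-k)V_k'(\varphi)\dd\varphi=V_k'(\alpha)\sin\alpha\cos\alpha,
\]
as one sees by differentiating $c_k\cos^{dk}\alpha\,\sin^{d(n-k)}\alpha$.
\end{proof}

\subsection{Variation under linear maps}

The tangent space of $\Gr_k$ at $E$ is $\mathrm{Hom}_\F(E,\F^n/E)$. A map $g\in GL_n(\F)$ acts on it by $T\mapsto \bar g\,T\,(g|_E)^{-1}$, where $\bar g$ is the induced map of quotients. The Jacobian of $E\mapsto gE$ is therefore
\begin{equation}\label{jac}
J_g(E)=|\det \bar g|^{dk}\,|\det(g|_E)|^{-d(n-k)}
=|\det g|^{dk}\det\bigl(\Pi_Eg^*g|_E\bigr)^{-dn/2}.
\end{equation}
Here determinants are taken over $\F$, in orthonormal bases. The function $J$ is real-analytic in $(g,E)$ and $\Gr_k$ is compact. Thus $\sigma_k(gA)=\int_AJ_g\dd\sigma_k$ is real-analytic in $g$, for every Borel set $A$.

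For a function $\Phi$ on $GL_n(\F)$ and a self-adjoint matrix $X$, write
\[
D_X^i\Phi(g)=\frac{\mathrm d^i}{\mathrm dt^i}\Big|_{t=0}\Phi(e^{tX}g),\qquad i=1,2.
\]
For a unit vector $v$ put
\[
X_{v,w}=vw^*+wv^*,\qquad \cL_v=\sum_wD^2_{X_{v,w}},
\]
where $w$ runs over an orthonormal basis of $\F^n$ viewed as a \emph{real} Euclidean space of dimension $dn$. The sum is the trace of a real quadratic form in $w$, so it does not depend on the basis.

\begin{lemma}\label{var}
Let $A\subset\Gr_k$ with $0<\sigma_k(A)<1$. Put $\alpha(g)=r(gA)$ and $M=M_{gA}$. At every $g\in GL_n(\F)$,
\begin{align}
D_X\alpha&=-\tr(MX),\label{v1}\\
\cL_v\alpha&=2d(n-2k)\langle Mv,v\rangle-4h_k(\alpha)|Mv|^2.\label{v2}
\end{align}
\end{lemma}

\begin{proof}
Replacing $A$ by $gA$, we may assume $g=I$. Fix $E$, and write $\Pi=\Pi_E$, $\Pi^\perp=I-\Pi$ and $s=|\Pi v|^2$. We have
\begin{align*}
\log\det(\Pi e^{2tX}|_E)&=2t\tr(\Pi X)+2t^2\bigl(\tr(\Pi X^2)-\tr(\Pi X\Pi X)\bigr)+O(t^3)\\
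&=2t\tr(\Pi X)+2t^2\|\Pi^\perp X\Pi\|_{HS}^2+O(t^3).
\end{align*}
By \eqref{jac}, at $g=I$,
\begin{equation}\label{dJ}
D_XJ=-d\tr\bigl((n\Pi-kI)X\bigr),\qquad
D_X^2J=(D_XJ)^2-2dn\|\Pi^\perp X\Pi\|_{HS}^2 .
\end{equation}
Integrating the first identity over $A$ gives \eqref{v1}.

For self-adjoint $T$ we have $\tr(TX_{v,w})=2\,\mathrm{Re}\langle Tv,w\rangle$, and so
\begin{equation}\label{pars}
\sum_w\bigl(\tr(TX_{v,w})\bigr)^2=4|Tv|^2.
\end{equation}
Choose the real basis so that $dk$ of its vectors lie in $E$ and $d(n-k)$ lie in $E^\perp$. If $w\in E$, then $\Pi^\perp X_{v,w}\Pi=(\Pi^\perp v)w^*$, which has squared norm $1-s$. If $w\in E^\perp$, then $\Pi^\perp X_{v,w}\Pi=w(\Pi v)^*$, which has squared norm $s$. Hence \eqref{dJ} and \eqref{pars} give
\begin{align*}
\cL_vJ&=4d^2\bigl[(n-k)^2s+k^2(1-s)\bigr]-2d^2n\bigl[(n-k)s+k(1-s)\bigr]\\
&=2d^2(n-2k)(ns-k).
\end{align*}
Integrating over $A$, we obtain
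\[
\cL_v\bigl(V_k(\alpha)\bigr)=2d(n-2k)V_k'(\alpha)\langle Mv,v\rangle .
\]
By the chain rule, \eqref{v1} and \eqref{pars}, the left side equals $V_k'(\alpha)\cL_v\alpha+4V_k''(\alpha)|Mv|^2$. This proves \eqref{v2}.
\end{proof}

\subsection{An extremal pair exists}

Fix $1\le k<l\le n-1$. Call a pair of Borel sets $A\subset\Gr_k$, $B\subset\Gr_l$ \emph{admissible} if
\[
\int_{\Gr_l\setminus B}R\one_A\dd\sigma_l=0.
\]
Equivalently, the flags $E\subset L$ with $E\in A$ and $L\notin B$ form a null set in the flag manifold. The pair $(A,\partial_lA)$ is admissible. The group $GL_n(\F)$ acts on the flag manifold by diffeomorphisms, so $(gA,gB)$ is admissible whenever $(A,B)$ is. Every admissible pair satisfies
\begin{equation}\label{triv}
\sigma_k(A)=\int_BR\one_A\dd\sigma_l\le\sigma_l(B).
\end{equation}
Define
\[
\delta=\sup\{r(A)-r(B):(A,B)\text{ admissible}\}.
\]
Caps show that $\delta\ge0$. The inequality in Theorem \ref{C} is the statement that $\delta=0$.

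\begin{lemma}\label{compact}
The operator $R:L^2(\Gr_k)\to L^2(\Gr_l)$ is compact.
\end{lemma}

\begin{proof}
This is a standard fact, and we include a proof. The operator factors through $L^2(\Gr_{k+1})$, so we may assume $l=k+1$. Let $T=R^*R$ and fix $E_0\in\Gr_k$. Then $T^kf(E_0)=\E f(E_k)$, where
\[
E_0\subset L_1\supset E_1\subset\dots\subset L_k\supset E_k
\]
is a random chain with each step chosen uniformly. These chains form a connected compact real-analytic manifold, an iterated bundle of projective spaces. The law of the random chain has a smooth density on it.

The endpoint map to $\Gr_k$ is analytic. It is onto, since each passage from $E_i$ to $E_{i+1}$ can increase by one the dimension of the intersection with a given target. By Sard's theorem the map is a submersion at some point. By analyticity it is a submersion almost everywhere. Hence $E_k$ has a density $\kappa\in L^1(\sigma_k)$.

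Let $U$ be the orthogonal or unitary group. For $u\in U$, invariance gives
\[
T^kf(uE_0)=\int f(uE)\kappa(E)\dd\sigma_k(E)=\int f(E)\kappa(u^{-1}E)\dd\sigma_k(E).
\]
An operator $L^2(\Gr_k)\to L^2(U)$ of this form has norm at most $\|\kappa\|_1$, and is Hilbert--Schmidt when $\kappa$ is bounded. Approximating $\kappa$ in $L^1$ shows that $T^k$ is compact. Since $T$ is self-adjoint, $T$ is compact, and therefore so is $R$.
\end{proof}

\begin{lemma}\label{exist}
The supremum $\delta$ is attained.
\end{lemma}

\begin{proof}
Take a maximizing sequence $(A_j,B_j)$. Along a subsequence, $\one_{A_j}\to f_1$ and $1-\one_{B_j}\to f_2$ weakly in $L^2$, where $0\le f_1,f_2\le1$. By Lemma \ref{compact}, $\langle Rf_1,f_2\rangle=0$. Thus $f_1(E)f_2(L)=0$ for almost every flag, and the pair $A=\{f_1>0\}$, $B=\{f_2=0\}$ is admissible. Moreover,
\[
\sigma_k(A)\ge\int f_1=\lim\sigma_k(A_j),\qquad \sigma_l(B)\le1-\int f_2=\lim\sigma_l(B_j).
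\]
Hence $r(A)-r(B)\ge\delta$.
\end{proof}

\subsection{Extremal families are caps}

Let $(A,B)$ be an admissible pair with $r(A)-r(B)=\delta$, and assume that both radii lie in $(0,\pi/2)$. Put
\[
\alpha(g)=r(gA),\qquad\beta(g)=r(gB),\qquad W=\alpha-\beta .
\]
The function $W$ is real-analytic on $GL_n(\F)$ and attains its maximum at $I$. It satisfies $W(ug)=W(g)$ for every linear isometry $u$. With $M=M_{gA}$ and $M'=M_{gB}$, Lemma \ref{var} gives
\begin{align}
D_XW={}&\tr\bigl((M'-M)X\bigr),\label{W1}\\
\cL_vW={}&2d(n-2k)\langle Mv,v\rangle-2d(n-2l)\langle M'v,v\rangle\notag\\
&-4h_k(\alpha)|Mv|^2+4h_l(\beta)|M'v|^2.\label{W2}
\end{align}
In particular $M_A=M_B$, by \eqref{W1} at $g=I$.

\begin{lemma}\label{noniso}
$M_A\ne0$.
\end{lemma}

\begin{proof}
Suppose $M_A=M_B=0$. We evaluate everything at $g=e^Y$, with $Y$ self-adjoint and small. By smoothness, $M$ and $M'$ are $O(\|Y\|)$.

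\emph{Case 1: $W(e^Y)$ is not constant near $Y=0$.} By analyticity and maximality,
\[
W(e^Y)=\delta+H(Y)+O(\|Y\|^{j+1}),
\]
where $H\le0$ is a nonzero homogeneous polynomial of degree $j\ge2$. The expansion may be differentiated. By polar decomposition, $W(e^{tX}e^Y)=W(e^{Z})$ with
\[
Z=Z(t,Y)=\tfrac12\log(e^Ye^{2tX}e^Y).
\]
The map $Z$ is analytic, with $Z(0,Y)=Y$ and $Z(t,0)=tX$. The chain rule gives, uniformly for bounded $X$,
\begin{equation}\label{taylor}
D_XW(e^Y)=O(\|Y\|^{j-1}),\qquad D_X^2W(e^Y)=\partial_X^2H(Y)+O(\|Y\|^{j-1}),
\end{equation}
where $\partial_X$ is the ordinary directional derivative.

By \eqref{W1} and \eqref{taylor}, $M'-M=O(\|Y\|^{j-1})$. So \eqref{W2} becomes, uniformly in $v$,
\begin{equation}\label{lin}
\cL_vW=4d(l-k)\langle Mv,v\rangle+O\bigl(\|M\|^2+\|Y\|^{j-1}\bigr).
\end{equation}
The left side is $O(\|Y\|^{j-2})$ by \eqref{taylor}. Choosing $v$ with $|\langle Mv,v\rangle|=\|M\|$, we get
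\[
\|M\|\le C\bigl(\|M\|^2+\|Y\|^{j-2}\bigr).
\]
Since $M\to0$ as $Y\to0$, it follows that $M=O(\|Y\|^{j-2})$. Together with $M=O(\|Y\|)$, this gives $\|M\|^2=O(\|Y\|^{j-1})$.

Now sum \eqref{lin} over $v=e_1,\dots,e_n$, and use $\tr M=0$ and \eqref{taylor}. We obtain
\[
\sum_{i=1}^n\sum_w\partial^2_{X_{e_i,w}}H(Y)=O(\|Y\|^{j-1}).
\]
The left side is homogeneous of degree $j-2$, so it vanishes identically. The matrices $X_{e_i,w}$ span the real space of self-adjoint matrices. Hence $H$ is harmonic after a linear change of variables. Since $H\le0=H(0)$, the mean value property forces $H\equiv0$, a contradiction.

\emph{Case 2: $W(e^Y)$ is constant near $Y=0$.} Then $W$ is constant near $I$. Equations \eqref{W1} and \eqref{W2} give $M'=M$ and $\|M\|\le C\|M\|^2$. Therefore $M_{e^YA}=0$ for all small $Y$. By \eqref{v1}, for each self-adjoint $X$ the function $t\mapsto\sigma_k(e^{tX}A)$ is constant near $0$. By analyticity it is constant on $\R$.

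Let $E_0$ be a density point of $A$, and take $X=\Pi_{E_0^\perp}$. The graphs of linear maps $E_0\to E_0^\perp$ form a chart of full measure in $\Gr_k$. In this chart $\sigma_k$ has a continuous integrable density, and $e^{tX}$ is multiplication by $e^t$. The origin is a density point of $A$. So for every fixed ball of the chart, the measure of the part not covered by $e^{tX}A$ tends to $0$ as $t\to\infty$. Hence $\sigma_k(e^{tX}A)\to1$, which contradicts $\sigma_k(A)<1$.
\end{proof}

\begin{lemma}\label{rigid}
We have $r(A)=r(B)$, and $A$ is a cap up to a null set.
\end{lemma}

\begin{proof}
We work at $g=I$, where $\alpha-\beta=\delta\ge0$. The matrix $M_A=M_B$ is nonzero and has trace zero. So it has an eigenvalue $\lambda>0$, with a unit eigenvector $v$. By maximality, \eqref{W2} and \eqref{h},
\begin{align*}
0\ge\tfrac14\cL_vW&=d(l-k)\lambda-\bigl(h_k(\alpha)-h_l(\beta)\bigr)\lambda^2\\
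&=d(l-k)\,\lambda\Bigl(1-\frac{\lambda}{\sin\alpha\cos\alpha}\Bigr)+\bigl(h_l(\beta)-h_l(\alpha)\bigr)\lambda^2 .
\end{align*}
The first term is nonnegative by Lemma \ref{bath}. The second is nonnegative because $h_l$ is decreasing. Hence both vanish. Since $h_l$ is strictly decreasing, $\alpha=\beta$. Since $\lambda=\sin\alpha\cos\alpha$, Lemma \ref{bath} shows that $A$ is a cap.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose $\delta>0$, and take a maximizing pair $(A,B)$ from Lemma \ref{exist}. Then $r(A)>0$ and $r(B)<\pi/2$. By \eqref{triv}, $0<\sigma_k(A)\le\sigma_l(B)<1$. Lemma \ref{rigid} therefore applies and gives $\delta=0$, a contradiction. So $\delta=0$, and $r(\partial_lA)\ge r(A)$ for every Borel set $A$.

If equality holds and $0<r(A)<\pi/2$, then $(A,\partial_lA)$ is a maximizing pair. By Lemma \ref{rigid}, $A$ is a cap.
\end{proof}

\begin{proof}[Proof of Corollary \ref{orth}]
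The hyperplanes $y^\perp$ with $y\in A'$ lie outside $\partial_{n-1}A$. Hence
\[
V_1(\varphi')\le1-V_{n-1}(\varphi)=V_1(\pi/2-\varphi).
\]
For $\F=\C$ we have $V_1(\varphi)=\sin^{2(n-1)}\varphi$, so $V_1(\pi/4)=2^{1-n}$.
\end{proof}

\section{The S-inequality on the sphere}

Let $N$ be a gauge on $\F^n$. Define
\[
F(t)=\sigma(N\le t),\qquad \Psi(p)=\sigma(P_p).
\]
The function $\Psi$ is an increasing bijection of $[0,1]$, smooth with positive derivative on $(0,1)$. Define $a(t)\in[0,1]$ by $\Psi(a(t))=F(t)$. We will show that
\begin{equation}\label{goal}
\frac{a(t)}t\ge\frac{a(s)}s\qquad\text{whenever }0<s<t\text{ and }0<F(s)\le F(t)<1.
\end{equation}
This implies Theorem \ref{A}. Indeed, let $F(1)\ge\Psi(p)$ and $t>1$. If $F(t)=1$ there is nothing to prove. Otherwise $a(t)\ge ta(1)\ge tp$, and so $F(t)\ge\Psi(tp)$.

\subsection{Low dimensions}

Put $m=3$ if $\F=\R$, and $m=2$ if $\F=\C$. In dimension $n=m$ we have $\Psi(p)=p^d$ on $[0,1]$, so \eqref{goal} is linear in $F$.

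\begin{lemma}\label{base}
Let $n=m$. If $0<s<t$ and $F(t)<1$, then $F(s)\le(s/t)^dF(t)$.
\end{lemma}

\begin{proof}[Proof for $\F=\R$]
By scaling and rotating, assume that the maximum of $N$ on the sphere is $1$ and is attained at $e_1$. Then $t<1$. The seminorm $N$ is a maximum of functionals $\langle\cdot,y\rangle$ with $|y|\le1$, and the one that attains $N(e_1)$ has $y=e_1$. Each function $\arcsin\langle\cdot,y\rangle$ with $|y|\le1$ is $1$-Lipschitz for the geodesic distance. Therefore, in any dimension,
\begin{equation}\label{lip}
N(x)\ge|x_1|,\qquad \arcsin N\text{ is $1$-Lipschitz on the sphere.}
\end{equation}
Put $\lambda=t/s$. Differentiation shows that
\begin{equation}\label{asin}
y\mapsto\arcsin(\lambda y)-\arcsin y\quad\text{is increasing on }[0,1/\lambda].
\end{equation}
For $x\in S^2$ with $|x_1|\le s$, let $Tx$ be the point on the same meridian (with poles $\pm e_1$) whose first coordinate is $\lambda x_1$. The map $T$ is injective, and by Archimedes' theorem it multiplies area by $\lambda$. If $N(x)\le s$, then $|x_1|\le s$, and \eqref{lip} and \eqref{asin} give
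\[
\arcsin N(Tx)\le\arcsin s+\arcsin(\lambda|x_1|)-\arcsin|x_1|\le\arcsin t .
\]
So $T$ maps $\{N\le s\}$ into $\{N\le t\}$, and $\lambda F(s)\le F(t)$.
\end{proof}

\begin{proof}[Proof for $\F=\C$]
We use the level-set argument of Nicola and Tilli \cite{NiT}, in the spherical form found in \cite{KNOT,Fr}. Identify $\C P^1$ with the round sphere $S^2$ of area $4\pi$. The restriction of $\log N$ to the unit sphere of $\C^2$ descends to a function $u$ on $S^2$. In a stereographic coordinate $\zeta$,
\[
u=\log N(1,\zeta)-\tfrac12\log(1+|\zeta|^2),\qquad \Delta_{S^2}=\tfrac14(1+|\zeta|^2)^2\Delta_\zeta .
\]
Since $F(t)<1$, we have $N\not\equiv0$. Hence $u\in L^1(S^2)$ and $\Delta_{S^2}u\ge-\frac12$ in the sense of distributions.

Assume first that $u$ is smooth, and let $f(\tau)=F(e^\tau)$. Let $\tau$ be a regular value of $u$ with $0<f(\tau)<1$, and let $\ell$ be the length of $\{u=\tau\}$. The divergence theorem and the coarea formula give
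\[
\int_{u=\tau}|\nabla u|=-\int_{u>\tau}\Delta u\le2\pi(1-f),\qquad \int_{u=\tau}\frac1{|\nabla u|}=4\pi f'.
\]
By the isoperimetric inequality on $S^2$ and the Cauchy--Schwarz inequality,
\[
16\pi^2f(1-f)\le\ell^2\le8\pi^2(1-f)f'.
\]
By Sard's theorem, $(\log f)'\ge2$ almost everywhere on $\{0<f<1\}$. The increment of a nondecreasing function is at least the integral of its derivative, so the claim follows.

In general, average the rotations of $u$ against a smooth approximate identity on $SO(3)$. This gives smooth functions $u_j\to u$ in $L^1$ with $\Delta u_j\ge-\frac12$. The claim passes to the limit when $s$ and $t$ are continuity points of $F$ and $F(t)<1$. Right continuity of $F$ gives the remaining cases.
\end{proof}

This proves \eqref{goal} for $n=m$. The only case with $n<m$ is $\R^2$, where $F=\frac2\pi\arcsin a$. Normalize $N$ as in \eqref{lip}, so that $a(s)\le s$ and $t<1$. The circle $\R P^1$ has length $\pi$. It consists of two arcs joining a point where $N\le s$ to a point where $N=1$. By \eqref{lip}, each arc meets $\{s<N\le t\}$ in length at least $\arcsin t-\arcsin s$. With $\lambda=t/s$, this and \eqref{asin} give
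\[
\arcsin a(t)-\arcsin a(s)\ge\arcsin t-\arcsin s\ge\arcsin(\lambda a(s))-\arcsin a(s).
\]
This is \eqref{goal}.

\subsection{Higher dimensions}

Let $n>m$. For $L\in\Gr_m$, let $F_L$ be the distribution function of $N$ on the unit sphere of $L$. Then $F=\int F_L\dd\sigma_m(L)$. For $0<s<t$ we have
\[
F_L(t)-F_L(s)\ge\bigl(1-(s/t)^d\bigr)\bigl(F_L(t)-\one_{\{F_L(t)=1\}}\bigr).
\]
If $F_L(t)<1$ this is Lemma \ref{base}, and otherwise the right side is zero. Integrate over $L$, divide by $t-s$, and let $s\uparrow t$. At every point where $F$ is differentiable we get
\begin{equation}\label{diff}
tF'(t)\ge d\bigl(F(t)-G(t)\bigr),\qquad\text{where } G(t)=\sigma_m\{L:F_L(t)=1\}.
\end{equation}

Suppose $0<F(t)<1$. Let $A_t\subset\Gr_1$ be the set of lines whose unit vectors satisfy $N>t$. Its measure is $1-\Psi(a(t))=V_1(\arccos a(t))$, and its shadow is $\partial_mA_t=\{L:F_L(t)<1\}$. Theorem \ref{C} with $(k,l)=(1,m)$ gives
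\begin{equation}\label{G}
G(t)\le\Psi_m(a(t)),\qquad\text{where }\Psi_m(p)=\sigma_m\{L:|\Pi_Le_1|\le p\}.
\end{equation}

On $L$ we have $|x_1|=|\langle x,\Pi_Le_1\rangle|$. Therefore
\[
\Psi(p)=\int\min\bigl\{1,(p/|\Pi_Le_1|)^d\bigr\}\dd\sigma_m(L).
\]
The integrand is locally Lipschitz in $p>0$, uniformly in $L$, and the law of $|\Pi_Le_1|$ has no atoms. Differentiating under the integral gives
\begin{equation}\label{model}
p\Psi'(p)=d\bigl(\Psi(p)-\Psi_m(p)\bigr),\qquad0<p<1.
\end{equation}

Combining \eqref{diff}, \eqref{G} and \eqref{model}, for almost every $t$ with $0<F(t)<1$,
\[
t\,\Psi'(a(t))\,a'(t)=tF'(t)\ge a(t)\,\Psi'(a(t)).
\]
Thus $(\log a)'(t)\ge1/t$ at these points. Since $\log a$ is nondecreasing, integration gives \eqref{goal}. Theorem \ref{A} is proved. \qed

\section{Consequences}

\begin{proof}[Proof of Theorem \ref{B}]
Under $\nu$, the variable $\log|x|$ has density $\rho(s)=c\,e^{dns}f(e^s)$, which is log-concave. Put
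\[
\eta(s)=\sigma(e^{-s}K)-\sigma(e^{-s}P_p).
\]
By Theorem \ref{A}, $\eta(s)\ge0$ implies $\eta(s')\ge0$ for all $s'<s$. So $\{\eta<0\}$ is empty or is an interval unbounded to the right. Let $\eta_+$ and $\eta_-$ be the positive and negative parts of $\eta$. In polar coordinates,
\[
\nu(e^bK)-\nu(e^bP_p)=I_+(b)-I_-(b),\qquad I_\pm(b)=\int\eta_\pm(s)\rho(s+b)\dd s.
\]
Assume $I_+(0)\ge I_-(0)$, and let $b>0$. We must show that $I_+(b)\ge I_-(b)$.

If $I_-(0)=0$, then $\rho$ vanishes almost everywhere on $\{\eta<0\}$. This set is stable under translation to the right, so $I_-(b)=0$ and we are done.

Suppose $I_-(0)>0$. Log-concavity gives $\rho(x+b)\rho(y)\ge\rho(x)\rho(y+b)$ for $x<y$. Integrate this against $\eta_+(x)\eta_-(y)$, which vanishes unless $x<y$. We get
\[
I_+(b)I_-(0)\ge I_+(0)I_-(b)\ge I_-(0)I_-(b),
\]
and the result follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pel}]
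We may assume $0<\gamma(K)<1$. Then $K$ differs from a gauge body by a Lebesgue null set. Apply Theorem \ref{B} to the density $\pi^{-n}e^{-|z|^2}$, for which $1-\gamma(P_p)=e^{-p^2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hull}]
Let $K$ be the closed convex hull of $A$, and let $B^n$ be the unit ball. Since $\sigma(A)>0$, the set $K$ is a gauge body. It lies in $B^n$ and satisfies $\sigma(K)\ge\sigma(P_p)$. By Theorem \ref{A},
\[
\frac{\vol K}{\vol B^n}=\int_0^1nr^{n-1}\sigma(K/r)\dd r\ge\int_0^1nr^{n-1}\sigma(P_p/r)\dd r=\frac{\vol(P_p\cap B^n)}{\vol B^n}.
\]
Finally, $\vol K=\vol(\conv A)$ and $\conv(P_p\cap S^{n-1})\subset P_p\cap B^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mom}]
The radial part of $X$ cancels in both ratios, so we may assume that $X$ has law $\sigma$. We may also assume $N\not\equiv0$ and, after scaling, $\E N(X)^q=\E|X_1|^q$. By Theorem \ref{A}, $F(s)\ge\Psi(s)$ implies $F(t)\ge\Psi(t)$ for $t>s>0$. Both functions equal $1$ for large $t$. So there is $t_0\in[0,\infty)$ with $F\le\Psi$ on $(0,t_0)$ and $F\ge\Psi$ on $(t_0,\infty)$. For $r>0$,
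\[
\E|X_1|^r-\E N(X)^r=r\int_0^\infty(F-\Psi)(t)\,t^{r-1}\dd t,
\]
and this vanishes for $r=q$. Hence
\[
\E|X_1|^p-\E N(X)^p=p\int_0^\infty(F-\Psi)(t)\,t^{q-1}\bigl(t^{p-q}-t_0^{p-q}\bigr)\dd t\ge0 .
\]
For the statement about polynomials, take $N=|Q|^{1/D}$ and the exponents $Dq<Dp$.
\end{proof}

\section{Monotonicity of the density is not sufficient}\label{counter}

Fix $n\ge2$. Let $u_r$ be the uniform probability measure on the ball of radius $r$ in $\R^n$. For large $r$, put $\nu=\frac12(u_1+u_r)$. This measure has a radially nonincreasing density. For the unit ball $K$,
\[
\nu(K)=\tfrac12(1+r^{-n}),\qquad\nu(2K)=\tfrac12(1+2^nr^{-n}).
\]
Choose $p$ with $\nu(P_p)=\nu(K)$. As $r\to\infty$ we have $\nu(P_{1/2})\to\frac12u_1(P_{1/2})<\frac12$, so $p>\frac12$ for large $r$. Under $u_r$, the variable $|x_1|$ has a nonincreasing density on $[0,r]$, so $u_r(P_1)\ge1/r$. Therefore, for large $r$,
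\[
\nu(2P_p)\ge\nu(P_1)\ge\tfrac12(1+r^{-1})>\nu(2K).
\]
Thus \eqref{S} fails for $\nu$. Conjecture~5.1 of \cite{La}, including the cases $n=2,3$ as they are quoted in \cite{La,NT2}, therefore needs a further hypothesis such as that of Theorem \ref{B}.

\end{document}
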